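# Limit laws for regular sequences and for reducible products of random matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the typical size and the logarithmic limit distribution of every $q$-regular sequence of algebraic numbers. The distribution is a finite mixture, with periodically fluctuating weights, of Brownian last-passage laws. The same method gives the limit law for products of i.i.d. invertible matrices under a second moment condition alone.

## 1. Introduction

A sequence $x$ is *$q$-regular* [1] if $x(m)=uA_wv$, where $w=w_1\cdots w_\ell$ is the base-$q$ expansion of $m$, most significant digit first. Here $A_w=A_{w_1}\cdots A_{w_\ell}$ for fixed square matrices $A_0,\dots,A_{q-1}$, and $u,v$ are a fixed row and column.

**Previous results.** Dumas [8], Heuberger–Krenn–Prodinger [13] and Heuberger–Krenn [12] found the asymptotics of $\sum_{m<N}x(m)$, that is, of the expectation of a random term. The maximal order is studied in [3, 7]. Neither describes a typical term. For Stern's sequence the mean has order $N^{0.584\ldots}$, while almost all terms have size $N^{0.571\ldots}$. The distribution of a random term is known for special families, notably output sums of transducers [14] and Stern's sequence, which is log-normal [6].

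The obstacle to a general result is that the $A_r$ may be singular and reducible, and $uA_wv$ may involve cancellation. The central limit theorem for matrix products goes back to Furstenberg–Kesten [10] and Le Page [15]. Benoist and Quint [4] proved it under a second moment condition for strongly irreducible laws. They also treat irreducible laws and reductive groups, where the limit need not be Gaussian [4, 5]. Barrientos and Malicet [2] recently removed irreducibility, assuming an exponential moment and a simple top Lyapunov exponent. To my knowledge, no limit law was known for general reducible products or for general regular sequences.

**New results.** Let $B=(B_\kappa)$ be a finite-dimensional centred Brownian motion with arbitrary, possibly singular, covariance. Let $\mathfrak C$ be a finite non-empty set of finite sequences of indices. We call
$$L_{\mathfrak C}(B)=\max_{(\kappa_0,\dots,\kappa_r)\in\mathfrak C}\ \sup_{0=t_0\le\dots\le t_{r+1}=1}\ \sum_{j=0}^r\bigl(B_{\kappa_j}(t_{j+1})-B_{\kappa_j}(t_j)\bigr)$$
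a *last-passage variable*.

**Theorem 1.** *Let $x$ be a $q$-regular sequence of algebraic numbers. There are disjoint sets $\mathcal N_1,\dots,\mathcal N_s$ of integers $m\ge2$, with $s\ge0$, on which $x$ has no zero. Elsewhere $x$ vanishes outside a set of density zero. For each $j$ there are $\lambda_j\in\mathbb R$, a last-passage variable $Z_j$ and a periodic Lipschitz function $\Phi_j\not\equiv0$ with the following properties.*

*(a) We have $\#\{m<N:m\in\mathcal N_j\}=N\Phi_j(\log_qN)+o(N)$. Moreover $|x(m)|=m^{\lambda_j+o(1)}$ as $m\to\infty$ in $\mathcal N_j$ outside a set of density zero.*

*(b) There is a set $\mathcal E$ of logarithmic density zero such that, for every bounded continuous $F$, as $N\to\infty$ outside $\mathcal E$,*
$$\frac1N\sum_{m<N,\ m\in\mathcal N_j}F\Bigl(\frac{\log|x(m)|-\lambda_j\log m}{\sqrt{\log m}}\Bigr)=\Phi_j(\log_qN)\,\mathbb EF(Z_j)+o(1).$$

*(c) If $Z_j$ is constant, then $Z_j=0$. In that case there is $C$ such that, for $N\notin\mathcal E$, all but $o(N)$ of the $m<N$ in $\mathcal N_j$ satisfy $\bigl|\log|x(m)|-\lambda_j\log m\bigr|\le C\log\log m$.*

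*(d) If $u$, $v$ and the $A_r$ have non-negative algebraic entries, one can take $\mathcal E=\emptyset$.*

By partial summation, the analogue of (b) for logarithmic averages holds with no exceptional set, with $\Phi_j$ replaced by its mean.

Write $\langle g\rangle=\log\max(\|g\|,\|g^{-1}\|)$.

**Theorem 2.** *Let $g_1,g_2,\dots$ be i.i.d. in $\mathrm{GL}_d(\mathbb C)$ with $\mathbb E\langle g_1\rangle^2<\infty$. Let $\Lambda_k$ be the sum of the $k$ largest Lyapunov exponents. Then, for suitable $B$ and $\mathfrak C_1,\dots,\mathfrak C_d$,*
$$\Bigl(\frac{\log\|\wedge^k(g_1\cdots g_n)\|-n\Lambda_k}{\sqrt n}\Bigr)_{1\le k\le d}\Longrightarrow\bigl(L_{\mathfrak C_k}(B)\bigr)_{1\le k\le d}.$$
*The limit for $k=1$ is Gaussian if the top exponent is simple. Every last-passage law occurs as the limit for $k=1$, for some $d$ and some law of $g_1$.*

Non-Gaussian limits arise from natural sequences. Let $x(m)$ count the weakly increasing subsequences of the $\ell$ digits of $m$. This sequence is $q$-regular. If the longest such subsequence has length $I$, then $2^I\le x(m)\le(\ell+1)^q2^I$. By Tracy and Widom [17], the limit in (b) is a multiple of the top eigenvalue of a traceless $q\times q$ GUE matrix.

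Section 9 characterises the Gaussian limits and shows that algebraicity cannot be dropped. It also shows that removing $\mathcal E$ in general is equivalent to a Diophantine statement which, to my knowledge, is open. We obtain no rates of convergence.

**Method.** Expanding a block triangular product bounds a coefficient from above by a last-passage value. The main task is the matching lower bound. We show that inserting bounded elements of a certain algebra at finitely many places typically increases a coefficient by at most a bounded factor. Suitable insertions then isolate any chosen path through the diagonal blocks. The resampling is in the spirit of pivoting arguments [16], and our chains resemble those of Giambruno and Zaicev [11].

## 2. Tools

We use the Wedderburn–Malcev, Skolem–Noether and discrete renewal theorems, and the three facts below. A semigroup is *strongly irreducible* if it preserves no finite union of proper non-zero subspaces.

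**(BQ)** [4, Theorems 4.11 and 1.1]. *Consider i.i.d. tuples of invertible real or complex matrices. Suppose that in each coordinate $\mathbb E\langle g\rangle^2<\infty$ and the support generates a strongly irreducible semigroup. Then the vector of log-norms of the $n$-fold products, centred by $n$ times the top exponents and divided by $\sqrt n$, converges to a centred Gaussian vector. If a coordinate has variance zero, its semigroup is bounded in $\mathrm{PGL}$.*

The complex case follows from the real one. Suppose a group is strongly irreducible over $\mathbb C$ but not over $\mathbb R$. Then a normal subgroup of finite index preserves a proper non-zero real subspace $W$, which must be a real form. By Schur's lemma the whole group lies in $\mathrm U(1)\cdot\mathrm{GL}(W)$, and unimodular scalars do not affect norms.

A linear recurrence $u(n)=\sum_iP_i(n)\beta_i^n$, with non-zero polynomials $P_i$ and distinct non-zero roots $\beta_i$, is *non-degenerate* if no $\beta_i/\beta_j$ with $i\ne j$ is a root of unity. Let $u$ be non-degenerate and put $\varrho=\max|\beta_i|$.

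**(R1)** (Evertse, van der Poorten–Schlickewei; see [9].) *If $u$ is algebraic, then $\log|u(n)|=n\log\varrho+o(n)$.*

**(R2)** *The set $\{n:|u(n)|<\varrho^n/n\}$ has upper Banach density zero.*

To prove (R2), write $u(n)=\varrho^nn^D(f(n)+O(1/n))$ with $D\ge0$ and $f(n)=\sum c_i\zeta_i^n$, where $|\zeta_i|=1$ and $c_i\neq0$. By non-degeneracy, $f$ vanishes identically on no arithmetic progression. So $f$ extends to an analytic function on the closure of $\{(\zeta_i^n)_i\}$ that vanishes identically on no component. Its zero set has Haar measure zero, and unique ergodicity gives (R2).

## 3. Timed walks

A *timed walk* is an i.i.d. sequence $\xi_k=(g_k,\tau_k)$ in the group $\mathrm{GL}_d(\mathbb C)\times\mathbb Z$, with durations $\tau_k\ge1$ and $\mathbb E(\langle g_1\rangle+\tau_1)^2<\infty$. Put $(G_k,T_k)=\xi_1\cdots\xi_k$.

The support $\Gamma^+$ of $\sum_{k\ge0}\mathrm{Law}(G_k,T_k)$ is a monoid. Let $\Gamma$ be the group it generates. Write $\Gamma_t=\{g:(g,t)\in\Gamma\}$, and define $\Gamma_t^+$ likewise. Let $H$ be the Zariski closure of $\Gamma_0$. Its linear span $\mathcal B$ is an algebra. Fix a decomposition $\mathcal B=S\oplus J$, where $S$ is a semisimple subalgebra and $J$ is the radical. Then $J^d=0$.

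The walk is *reduced* if:

1. the durations have greatest common divisor $1$, and $H$ is connected;
2. there is $\gamma\in\mathrm{GL}_d(\mathbb C)$ that normalises $\mathcal B$, commutes with $S$, and satisfies $\Gamma_t\subset\mathcal B\gamma^t$ for all $t$;
3. no quotient of distinct eigenvalues of $\gamma$ is a root of unity.

We twice use the following fact.

$(\ast)$ *If $\Gamma'$ is normal of finite index in $\Gamma$, then $\Gamma'\cap\Gamma^+$ generates $\Gamma'$.*

Indeed, $\Gamma^+$ maps onto $\Gamma/\Gamma'$. Choose $a_c,b_c\in\Gamma^+$ in the cosets $c,c^{-1}$, with $a_1=1$. Schreier's generators are $a_cga_{cg}^{-1}=(a_cgb_{cg})(a_{cg}b_{cg})^{-1}$ for $g\in\Gamma^+$.

**Lemma 3.** *For every timed walk there are a normal subgroup $\Gamma'$ of finite index and an integer $p\ge1$ with the following property. The products of the steps between successive visits to $\Gamma'$, with durations divided by $p$, form a reduced walk. If the matrices in $\Gamma$ are algebraic, its data $S,J,\gamma$ can be chosen over $\overline{\mathbb Q}$.*

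*Proof.* After dividing the durations by their gcd, choose $\gamma_0\in\Gamma_1$. It normalises $H$, the identity component $H^0$, and the algebra $\operatorname{span}H^0=S'\oplus J'$. Some power $\gamma_0^{p_1}$ acts trivially on $H/H^0$ and fixes each simple factor of the semisimple quotient of this algebra.

By Wedderburn–Malcev and Skolem–Noether, there is a unit $b$ of $\operatorname{span}H^0$ such that $b\gamma_0^{p_1}$ commutes with $S'$. A power $\gamma=(b\gamma_0^{p_1})^{p_2}$ satisfies condition 3. In the algebraic case all these choices can be made over $\overline{\mathbb Q}$. Put $p=p_1p_2$ and
$$\Gamma'=\{(g,t)\in\Gamma:\ p\mid t,\ g\in H^0\gamma_0^t\}.$$
This subgroup is normal, of finite index, and relatively open and closed.

The number of steps between visits has an exponential tail, so the induced walk has a second moment. Its monoid is $\Gamma^+\cap\Gamma'$, and by $(\ast)$ its group is $\Gamma'$. This group contains $(\gamma_0^p,p)$, and its part of duration zero is $\Gamma_0\cap H^0$, which is Zariski dense in $H^0$. ∎

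**Throughout Sections 4–6 the walk is reduced.** Call the $T_k$ *renewal times*. Put $\nu(t)=\max\{k:T_k\le t\}$ and $G^{(n)}=G_{\nu(n)}$. Let $R_n$ be the event that $n$ is a renewal time, and let $\mathbb P_n=\mathbb P(\,\cdot\mid R_n)$.

The renewal theorem gives $\mathbb P(R_n)\to1/\mathbb E\tau_1$. Hence estimates in probability, written $o_P$ and $O_P$, pass from $\mathbb P$ to $\mathbb P_n$. Uniformly in $t\ge0$,
$$\mathbb P(\text{no renewal time in }[t,t+L])\le\sum_{i\ge L}\mathbb P(\tau_1>i)\longrightarrow0\qquad(L\to\infty).\tag{1}$$
The second moment gives
$$\eta_n:=\log n+\max_{k\le n+1}(\langle g_k\rangle+\tau_k)=o_P(\sqrt n).$$

## 4. Cancellation is unlikely

**Lemma 4.** *We have $\mathbb P_n(G^{(n)}\in V)\to0$, uniformly over linear spaces $V$ of matrices with $\dim V<\dim\mathcal B$.*

*Proof.* Fix $(h,t_0)\in\Gamma^+$ with $t_0>0$. The sets $\Omega_i=h^i(\Gamma^+_{it_0})^{-1}\subset H$ increase with $i$. We first show that the Zariski closure $\Omega$ of their union is $H$.

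For $g\in\Gamma^+_{it_0}$, the map $y\mapsto h^iyg^{-1}$ sends $\Omega$ into itself, hence onto itself by Noetherianity. These maps belong to an action of the group $\{(g,t)\in\Gamma:t_0\mid t\}$. By $(\ast)$ this whole group preserves $\Omega$. Thus $\Omega\Gamma_0=\Omega$, and $\Omega=H$.

We now adapt Furstenberg's maximum principle. Put $U_n(V)=\mathbb P(R_n,\ G^{(n)}\in V)$. Suppose the lemma fails, and let $e<\dim\mathcal B$ be minimal such that
$$\varepsilon:=\limsup_n\ \sup_{\dim V\le e}U_n(V)>0.$$
Choose $n_j\to\infty$ and $V_j$ of dimension $e$ with $U_{n_j}(V_j)\to\varepsilon$. For every fixed $k$,
$$U_{n_j}(V_j)=\mathbb E\bigl[U_{n_j-T_k}(G_k^{-1}V_j);\ T_k\le n_j\bigr]+o(1).$$
The integrand is bounded and has upper limit at most $\varepsilon$, so it tends to $\varepsilon$ in probability. After passing to a subsequence, $U_{n_j-t}(g^{-1}V_j)\to\varepsilon$ for all $(g,t)$ in a dense subset $D$ of $\Gamma^+$.

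For a finite set $F\times\{t\}\subset D$, let $\mathcal V_F$ be the set of $e$-dimensional spaces $V$ with $\#\{g^{-1}V:g\in F\}\le1/\varepsilon$. By minimality of $e$, intersections of distinct $e$-dimensional spaces have negligible mass. Since $U_n$ has total mass at most $1$, it follows that $V_j\in\mathcal V_F$ for large $j$.

The $\mathcal V_F$ are Zariski closed in the Grassmannian, so their intersection equals a finite subintersection. Hence $V_j$ lies in all of them for large $j$. By density of $D$, we get $\#\{g^{-1}V_j:g\in\Gamma_t^+\}\le1/\varepsilon$ for every $t$.

Thus each $\Omega_i$ moves $V_j$ to at most $1/\varepsilon$ spaces, and so the $H$-orbit of $V_j$ is finite. As $H$ is connected, $\mathcal BV_j=V_j$. But $V_j$ contains an invertible matrix, so $e\ge\dim\mathcal B$, a contradiction. ∎

For a fixed integer $K\ge1$, put $k_j=\nu(jn/K)$ for $0\le j\le K$, and $Y_j=g_{k_{j-1}+1}\cdots g_{k_j}$.

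**Lemma 5 (insertion).** *For every linear form $\phi$ on matrices, under $\mathbb P_n$,*
$$\sup_{b_j\in\mathcal B,\ \|b_j\|\le1}|\phi(b_0Y_1b_1\cdots Y_Kb_K)|\le O_P(1)\,|\phi(G^{(n)})|.$$

*Proof.* Fix $\varepsilon>0$, and take $L$ large and then $n$ large. Consider the stretch of the walk between the first and last renewal times in $[jn/K-2L,\,jn/K+2L]\cap[0,n]$. By (1), with probability at least $1-\varepsilon$, each of these $K+1$ stretches contains its time $jn/K$ and has duration $t_j\in[L,4L]$.

Condition on their endpoints and on all steps outside them. The stretches are then independent, with laws $\mathbb P_{t_j}$. Write their products as $b_j'\gamma^{t_j}$ with $b_j'\in\mathcal B$. Then $\phi(G^{(n)})=\Psi(b_0',\dots,b_K')$, where $\Psi$ is a multilinear form on $\mathcal B$ determined by the conditioning.

By Lemma 4, $b_j'$ lies in any given hyperplane of $\mathcal B$ with probability at most $\varepsilon/2$. Only finitely many laws occur. By compactness there is therefore $\delta=\delta(L)>0$ such that $\mathbb P(|\psi(b_j')|<\delta\|\psi\|)\le\varepsilon$ for all linear forms $\psi$ on $\mathcal B$.

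Start from unit vectors at which $|\Psi|$ attains its norm, and replace them one at a time by the $b_j'$. This gives
$$|\phi(G^{(n)})|\ge\delta^{K+1}\|\Psi\|$$
with conditional probability at least $1-(K+1)\varepsilon$.

Inserting $b_j$ in the $j$th stretch replaces $b'_j$ by another element of $\mathcal B$, because $\gamma$ normalises $\mathcal B$. For fixed $L$ its norm is $O_P(1)$, uniformly in $\|b_j\|\le1$. So the supremum is at most $O_P(1)\|\Psi\|$. ∎

## 5. The diagonal blocks

Write $S=\bigoplus S_i$, where $S_i$ is a full matrix algebra with identity $e_i$. Let $\pi_\alpha$ be the spectral projections of $\gamma$. A *state* is a pair $\kappa=(i,\alpha)$ with $e_\kappa:=e_i\pi_\alpha\ne0$. The $e_\kappa$ sum to $1$ and commute with $S$ and $\gamma$.

For $\xi=(g,t)\in\Gamma$ write
$$g=(s(\xi)+\jmath(\xi))\gamma^t,\qquad s(\xi)\in S,\quad \jmath(\xi)\in J.\tag{2}$$
Then $s$ is a homomorphism, and so is $\rho_\kappa(\xi)=\alpha^te_is(\xi)\in S_i^\times$. On $\Gamma_0$, the map $\rho_\kappa$ is the restriction of an irreducible representation of the connected group $H$. Therefore $\rho_\kappa(\Gamma^+)$ is strongly irreducible. Also $\langle\rho_\kappa(\xi_k)\rangle=O(\langle g_k\rangle+\tau_k)$.

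Let $\lambda_\kappa$ be the top exponent of $\rho_\kappa(\xi_1)$ divided by $\mathbb E\tau_1$. For $k\le l$ and $0\le t\le1$, put
$$W_\kappa(k,l)=\log\|\rho_\kappa(\xi_{k+1}\cdots\xi_l)\|,\qquad X_\kappa(k,l)=W_\kappa(k,l)-\lambda_\kappa(T_l-T_k),$$
$$X^n_\kappa(t)=X_\kappa(0,\nu(nt))/\sqrt n.$$

**Lemma 6.** *Under $\mathbb P$ and under $\mathbb P_n$, the process $X^n=(X^n_\kappa)$ converges in law, for the uniform norm, to the same centred Brownian motion $B$. Moreover*
$$\max_{k\le l\le n}|X_\kappa(k,l)-X_\kappa(0,l)+X_\kappa(0,k)|=o_P(\sqrt n).$$

*Proof.* The quantity $X_\kappa$ is the log-norm for $\rho(g,t)=e^{-\lambda_\kappa t}\rho_\kappa(g,t)$, which has exponent zero. By (BQ), the vector $(X_\kappa(0,n)/\sqrt n)_\kappa$ has a centred Gaussian limit. We drop $\kappa$ from the notation.

*Step 1.* There are $c_0,C>0$ such that, for all matrices $y$ and all $k$,
$$\mathbb P\bigl(\|y\rho(\xi_1\cdots\xi_k)\|\ge e^{-C\sqrt k}\|y\|\bigr)\ge c_0,\tag{3}$$
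and likewise with $y$ on the right.

To see this, choose $L$ such that the images of products of at most $L$ steps span the full matrix algebra. By compactness there is $\delta>0$ with
$$\sum_{i\le L}\mathbb P\bigl(\|y\rho(\xi_1\cdots\xi_i)y'\|\ge\delta\|y\|\|y'\|\bigr)\ge\delta\qquad\text{for all }y,y'.$$
For $k>L$, take $y'$ to be an independent product of $k-L$ steps. Its norm is at least $e^{-O(\sqrt k)}$ with probability at least $1/2$. The remaining at most $L$ steps cost a bounded factor with probability at least $1/2$. The case $k\le L$ is immediate. This proves (3).

*Step 2.* An Ottaviani-type argument gives
$$\mathbb P\Bigl(\max_{k\le l\le h}X(k,l)>a+2C\sqrt h\Bigr)\le c_0^{-2}\,\mathbb P(X(0,h)>a).\tag{4}$$
Indeed, stop at the first $l$ for which some $X(k,l)$ exceeds $a+2C\sqrt h$. By (3), $X(k,h)>a+C\sqrt h$ with conditional probability at least $c_0$. Now read the steps backwards from $h$, stop at the first $k$ with $X(k,h)>a+C\sqrt h$, and apply (3) on the other side.

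*Step 3.* Cut $[0,n]$ into $K$ nearly equal intervals with integer endpoints. Let $\Sigma_j$ be the sum of $X$ over the first $j$ intervals. Let $\omega$ be the maximum of $|X|$ on the $K$ intervals and of $X$ on all their subintervals. By (4) and the Gaussian tail,
$$\lim_{K\to\infty}\limsup_n\mathbb P(\omega>\varepsilon\sqrt n)=0\qquad(\varepsilon>0).$$
By subadditivity, $D=\Sigma_K-X(0,n)\ge0$. The two terms, divided by $\sqrt n$, have the same limit law, so $D=o_P(\sqrt n)$.

Let $k\le l$ lie in the $i$th and $j$th intervals. Subadditivity gives $X(k,l)\le\Sigma_j-\Sigma_i+3\omega$. Using such upper bounds in $X(k,l)\ge X(0,n)-X(0,k)-X(l,n)$ gives
$$X(k,l)=\Sigma_j-\Sigma_i+O(\omega+D).$$
Jointly in $\kappa$, the $\Sigma_j/\sqrt n$ converge to a Brownian motion sampled at the times $j/K$. Letting $K\to\infty$, and using that $\nu(nt)/n\to t/\mathbb E\tau_1$ uniformly, proves both claims under $\mathbb P$.

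Finally, stop the walk at the first renewal time after $n-\sqrt n$. This changes $X^n$ by $o_P(1)$. Given the stopped walk, the probability of $R_n$ is $1/\mathbb E\tau_1+o_P(1)$, by (1) and the renewal theorem. So the limit under $\mathbb P_n$ is the same. ∎

## 6. Coefficients are last-passage values

Let $\phi$ be a linear form on matrices. A chain of states $c=(\kappa_0,\dots,\kappa_r)$ has *$r$ jumps*. It is *admissible* if $\phi$ does not vanish identically on
$$V_c=Se_{\kappa_0}Je_{\kappa_1}\cdots Je_{\kappa_r}\mathbb C[\gamma].$$
This forces $r<d$. Let $\mathfrak C(\phi)$ be the set of admissible chains.

For a non-empty set $\mathfrak C$ of chains, let $\lambda(\mathfrak C)$ be the largest $\lambda_\kappa$ occurring in it. Obtain $\mathfrak C^*$ by deleting all states with smaller $\lambda_\kappa$ and discarding empty chains.

**Proposition 7.** *Put $\mathfrak C=\mathfrak C(\phi)$. If $\mathfrak C=\emptyset$, then $\phi(G_k)=0$ for all $k$. Otherwise there are non-degenerate recurrences $u_c$, $c\in\mathfrak C$, each having $1$ as a root, such that under $\mathbb P_n$*
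$$-d\,\Delta(n)-o_P(\sqrt n)\le\log|\phi(G^{(n)})|-\lambda(\mathfrak C)n-\sqrt n\,L_{\mathfrak C^*}(X^n)\le o_P(\sqrt n),$$
*where $\Delta(n)=\max_c\log^+(1/|u_c(n)|)$. If $\phi,S,J,\gamma$ are defined over $\overline{\mathbb Q}$, the $u_c$ are algebraic.*

By (R2), the set $E_\phi=\{n:\Delta(n)>\log n\}$ has upper Banach density zero.

*Proof.* Below, $n$ is large and $C$ depends only on the walk. For a chain $c$ put
$$M_c=\max_{0=l_0\le\dots\le l_{r+1}=\nu(n)}\ \sum_{j=0}^rW_{\kappa_j}(l_j,l_{j+1}).$$
Let $M_c^K$ be the same maximum with all $l_j\in\{k_0,\dots,k_K\}$. Let $M$ be the maximum of $M_c$ over $\mathfrak C$, and $M_{>r}$ its maximum over the admissible chains with more than $r$ jumps. An empty maximum is $-\infty$.

*Step 1: asymptotics of $M$.* Write $l_j=\nu(nt_j)$. By Lemma 6, the sum defining $M_c$ equals, uniformly in the $t_j$,
$$n\sum_j\lambda_{\kappa_j}(t_{j+1}-t_j)+\sqrt n\sum_j\bigl(X^n_{\kappa_j}(t_{j+1})-X^n_{\kappa_j}(t_j)\bigr)+o_P(\sqrt n).$$
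A maximiser therefore spends total time $O_P(n^{-1/2})$ in states whose $\lambda_\kappa$ is not maximal within $c$. Collapsing these intervals moves each $t_j$ by $O_P(n^{-1/2})$. This makes the first sum maximal and changes the second by $o_P(1)$.

Rounding the resulting $t_j$ down to multiples of $1/K$ leaves the first sum unchanged. It changes the second by at most a constant times the modulus of continuity of $X^n$ at scale $1/K$. Hence, if $\mathfrak C\neq\emptyset$,
$$M=\lambda(\mathfrak C)n+\sqrt nL_{\mathfrak C^*}(X^n)+o_P(\sqrt n),\tag{5}$$
$$\lim_{K\to\infty}\limsup_n\mathbb P_n(M_c-M_c^K>\varepsilon\sqrt n)=0\qquad(\varepsilon>0).\tag{6}$$

*Step 2: expansion.* Fix $0=l_0\le\dots\le l_{r+1}=\nu(n)$ and put $n_j=T_{l_j}$. Take $b_0,b_{r+1}\in S$ and $b_1,\dots,b_r\in J$. Let $\Pi(b)$ be the product $g_1\cdots g_{\nu(n)}$ with $b_j$ inserted after the first $l_j$ steps, in the order of $j$.

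Expand every $g_k$ by (2). The term that uses no $\jmath(\xi_k)$ is
$$\Pi^0(b)=b_0s^{(0)}\gamma^{n_1-n_0}\,b_1s^{(1)}\gamma^{n_2-n_1}\cdots b_rs^{(r)}\gamma^{n_{r+1}-n_r}\,b_{r+1},$$
where $s^{(j)}=s(\xi_{l_j+1}\cdots\xi_{l_{j+1}})$. There are at most $n^d$ other non-zero terms, and each has $r'>r$ factors from $J$.

In such a term, insert $1=\sum e_\kappa$ in each of the $r'+1$ gaps determined by these factors. The piece indexed by a chain $c'$ lies in $V_{c'}$, so $\phi$ kills it unless $c'$ is admissible. For $k\le l\le\nu(n)$ we have
$$\|e_\kappa s(\xi_{k+1}\cdots\xi_l)\gamma^{T_l-T_k}\|\le n^Ce^{W_\kappa(k,l)}.$$
Each step that contributes a factor from $J$ costs at most $e^{C\eta_n}$, including the cost of attaching that step to an adjacent gap. Therefore
$$|\phi(\Pi(b))-\phi(\Pi^0(b))|\le e^{C\eta_n+M_{>r}}\prod_j\|b_j\|.\tag{7}$$
Applying the same argument to all terms, without insertions, gives
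$$|\phi(G^{(n)})|\le e^{C\eta_n+M}.\tag{8}$$
With (5), this proves the upper bound. If $\mathfrak C=\emptyset$, then $\phi$ kills every piece, which proves the first assertion.

*Step 3: isolating a chain.* Fix $c\in\mathfrak C$ and write $\kappa_j=(i_j,\alpha_j)$. Choose $a_0\in Se_{i_0}$ and $a_j\in Je_{i_j}$ for $1\le j\le r$ such that $\phi$ does not vanish identically on $a_0e_{\kappa_0}\cdots a_re_{\kappa_r}\mathbb C[\gamma]$. In the algebraic case choose them algebraic.

Let $\gamma=\gamma_s\gamma_u$ be the multiplicative Jordan decomposition. Conjugation by either factor preserves $Je_{i_j}$. Decompose $a_j$ into eigenvectors for conjugation by $\gamma_s$. Only the eigenvalue $\beta_j=\alpha_{j-1}/\alpha_j$ contributes to the product. So we may assume $\gamma_sa_j\gamma_s^{-1}=\beta_ja_j$ for $j\ge1$.

Then $\pi_{\alpha_{j-1}}a_j=a_j\pi_{\alpha_j}$. With $a=a_0\cdots a_r$, it follows that $a_0e_{\kappa_0}\cdots a_re_{\kappa_r}=a\pi_{\alpha_r}$. Consequently
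$$u_c(n)=\alpha_r^{-n}\phi(a\gamma^n)$$
is a recurrence having $1$ as a root. It is non-degenerate by condition 3.

The elements $a_j'=\gamma_u^{-n_j}a_j\gamma_u^{n_j}=\beta_j^{n_j}\gamma^{-n_j}a_j\gamma^{n_j}$ lie in $Je_{i_j}$ and have norm at most $n^C$. Since $n_0=0$ and $n_{r+1}=n$, telescoping gives
$$\phi\bigl(a_0\gamma^{n_1-n_0}a_1'\gamma^{n_2-n_1}\cdots a_r'\gamma^{n_{r+1}-n_r}\bigr)=u_c(n)\prod_{j=0}^r\alpha_j^{n_{j+1}-n_j}.\tag{9}$$

Let $z_j$ be an entry of largest modulus of the matrix $e_{i_j}s^{(j)}\in S_{i_j}$, say in position $(v,w)$. If $f_{\cdot\cdot}$ denote the matrix units of $S_{i_j}$, then
$$z_je_{i_j}=\sum_hf_{hv}s^{(j)}f_{wh}.$$
So $z_0\cdots z_r$ times the left side of (9) is a sum of boundedly many values $\phi(\Pi^0(b))$ with $\|b_j\|\le n^C$. Hence
$$\sup_{\|b_j\|\le1}|\phi(\Pi^0(b))|\ge n^{-C}|u_c(n)|\exp\sum_jW_{\kappa_j}(l_j,l_{j+1}).\tag{10}$$

*Step 4: induction.* If all $l_j$ lie in $\{k_0,\dots,k_K\}$, Lemma 5 bounds $\phi(\Pi(b))$. Combining this with (7) and (10), for each fixed $K$ we get, with probability tending to one,
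$$|u_c(n)|\,e^{M_c^K}\le e^{C\eta_n}\bigl(|\phi(G^{(n)})|+e^{M_{>r}}\bigr).\tag{11}$$
By (6), every admissible $c$ with $r$ jumps therefore satisfies
$$M_c\le\Delta(n)+\max\bigl(\log|\phi(G^{(n)})|,\,M_{>r}\bigr)+o_P(\sqrt n).$$
Here we may assume $\Delta(n)<\infty$, since otherwise there is nothing to prove. As $M_{>d-1}=-\infty$, downward induction on $r$ gives
$$M\le\log|\phi(G^{(n)})|+d\,\Delta(n)+o_P(\sqrt n).$$
With (5), this is the lower bound. ∎

**Lemma 8.** *Suppose that $\langle g_1\rangle+\tau_1$ has an exponential moment and that $L_{\mathfrak C^*}(B)$ is constant. Then $L_{\mathfrak C^*}(B)=0$. Moreover, as $n\to\infty$ outside $E_\phi$, with $\mathbb P_n$-probability tending to one,*
$$\bigl|\log|\phi(G^{(n)})|-\lambda(\mathfrak C)n\bigr|\le C\log n,$$
*where $C$ depends only on the walk.*

*Proof.* Put $\lambda=\lambda(\mathfrak C)$. For a state $\kappa$ of $\mathfrak C^*$ we have $B_\kappa(1)\le L_{\mathfrak C^*}(B)$, so $B_\kappa=0$. By (BQ), $\rho_\kappa$ is projectively bounded. Thus $X_\kappa$ differs by $O(1)$ from the normalised log-determinant of $e^{-\lambda t}\rho_\kappa$. The latter is a random walk with mean and variance zero, so $X_\kappa$ is bounded.

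Choose $\lambda'<\lambda$ larger than the exponents of the other states of $\mathfrak C$. For these states, $W_\kappa(0,L)-\lambda'T_L$ has negative mean if $L$ is large. Cut the walk into blocks of $L$ steps and apply Chernoff's bound. With probability tending to one, $\eta_n\le C\log n$ and
$$W_\kappa(k,l)\le\lambda'(T_l-T_k)+C\log n\qquad(k\le l\le n).$$
So $M\le\lambda n+C\log n$, and (8) gives the upper bound.

Among the admissible chains containing a state of exponent $\lambda$, let $c$ have the largest number $r$ of jumps. Then $M_{>r}\le\lambda'n+C\log n$ and $M_c^1\ge\lambda n-C$. Now (11) with $K=1$ gives the lower bound. ∎

## 7. Proof of Theorem 2

Apply Lemma 3 to the timed walk $(\bigoplus_k\wedge^kg_i,\,1)_{i\ge1}$. Let $\mathfrak D_k$ be the union of the sets $\mathfrak C(\phi)$ over the entries $\phi$ of the $k$th block. Let $E$ be the union of the finitely many sets $E_\phi$. Take maxima in Proposition 7. For $n\notin E$, under $\mathbb P_n$,
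$$\log\|\wedge^k(g_1\cdots g_{pn})\|=\lambda(\mathfrak D_k)n+\sqrt nL_{\mathfrak D_k^*}(X^n)+o_P(\sqrt n).\tag{12}$$

We claim that (12) holds under $\mathbb P$ for all $n$. Since $E$ has upper Banach density zero, for every $L$ there is $L'$ such that each interval $[n-L',n]$ contains a subinterval of length $L$ avoiding $E$. By (1), this subinterval contains a renewal time $n'$, except with probability tending to zero as $L\to\infty$.

There are at most $L'+1$ candidates for $n'$, so a union bound gives (12) at $n'$. Passing from $n'$ to $n$ changes the left side by $O_P(1)$ and the right side by $o_P(\sqrt n)$. This proves the claim.

Adding fewer than $p$ further factors also costs $O_P(1)$. Lemma 6 now gives the joint convergence, with Brownian motion $B/\sqrt p$. Necessarily $\lambda(\mathfrak D_k)=p\Lambda_k$.

Next suppose the top exponent is simple. On each quotient $J^i\mathbb C^d/J^{i+1}\mathbb C^d$ of the first block, the reduced walk acts by $s(\xi)\gamma^t$. This splits according to the $e_\kappa$, and each non-zero summand has $\rho_\kappa$ as a composition factor. The Lyapunov spectrum is the union, with multiplicity, of the spectra of the composition factors. So $\mathfrak D_1^*$ involves only one state, and the limit is Gaussian.

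Finally, let $B$ and $\mathfrak C$ be arbitrary. Let $g_i$ have one upper bidiagonal block for each chain, with diagonal entries $\exp(B_{\kappa_j}(i)-B_{\kappa_j}(i-1))$ and ones above the diagonal. Each entry of $g_1\cdots g_n$ is a sum of $n^{O(1)}$ non-negative path weights. Hence
$$\log\|g_1\cdots g_n\|=L_{\mathfrak C}(B(n\,\cdot))+o_P(\sqrt n),$$
and Brownian scaling finishes the proof. ∎

## 8. Proof of Theorem 1

**Preparation.** A representation built from a basis of the $q$-kernel of $x$ has algebraic entries, so we assume that ours does. By adding a new initial state with a loop labelled $0$, we may assume $uA_0=u$. Leading zeros then do not matter. This last step preserves non-negativity.

Choose a word $z$ containing a non-zero digit such that $A_z$ has the least possible rank $d$. In case (d), replace $z$ by a power so that $A_z$ and $A_z^2$ have the same zero pattern. Replacing $q$ by $q^{|z|}$, we may assume that $z$ is a single non-zero digit. Almost all integers contain this digit. If $d=0$, the theorem thus holds with $s=0$.

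**Passing to invertible matrices.** Let $d\ge1$ and factor $A_z=PQ$ through $\overline{\mathbb Q}^{\,d}$. For a word ending in $z$, put $h(wz)=QA_wP$. Then $h$ is multiplicative. Also $h(wz)$ is invertible, because $A_{zwz}=Ph(wz)Q$ has rank at least $d$.

The denominators and all conjugates of the entries of $h(w)$ are at most $e^{O(|w|)}$ in size. Taking the field norm of $\det h(w)\neq0$ gives $|\det h(w)|\ge e^{-O(|w|)}$. Hence $\langle h(w)\rangle=O(|w|)$.

Cut a sequence of independent uniform digits after each $z$. The pieces $w$ give a timed walk $(h(w),|w|)$. Lemma 3 groups them into i.i.d. words $y_1,y_2,\dots$ such that $(g_k,\tau_k)=(h(y_k),|y_k|/p)$ is a reduced walk. It is algebraic and has an exponential moment. The possible values of $y_1$ form a prefix code $\mathcal K$.

Every word containing $z$ factors uniquely as $ayb$, where:

- $a=a'z$ ends at the first $z$;
- $y$ is a concatenation of words of $\mathcal K$;
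- $b$ has no prefix in $\mathcal K$.

For the integer $m$ with this expansion,
$$x(m)=\phi_{a,b}(h(y)),\qquad\text{where }\ \phi_{a,b}(g)=uA_{a'}PgQA_bv.$$
Call $\mathfrak C(\phi_{a,b})$ the *type* of $(a,b)$ and of $m$. It does not depend on leading zeros, and there are only finitely many types. The empty type forces $x(m)=0$.

Let $\mathfrak C_1,\dots,\mathfrak C_s$ be the non-empty types that occur. Let $\mathcal N_j$ consist of the $m\ge2$ of type $\mathfrak C_j$ with $x(m)\ne0$. Put
$$\lambda_j=\frac{\lambda(\mathfrak C_j)}{p\log q},\qquad Z_j=\frac{L_{\mathfrak C_j^*}(B)}{\sqrt{p\log q}}.$$

**The weights.** Let $I_a\subset[0,1)$ be the interval of reals whose expansion starts with $a$. These intervals are disjoint. Also $\sum_bq^{-|b|}=\mathbb E|y_1|<\infty$. For $\ell\in\mathbb Z$ and $0<\theta\le1$ put
$$\Phi_j(\ell+\log_q\theta)=\frac1{\theta\,\mathbb E\tau_1}\sum q^{-|b|}\,\bigl|I_a\cap[0,\theta)\bigr|,$$
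summed over the pairs of type $\mathfrak C_j$ with $|a|+|b|\equiv\ell\pmod p$. The substitution $a\mapsto0a$ shows that $(\ell,\theta)$ and $(\ell+1,\theta/q)$ give the same value. Thus $\Phi_j$ is well defined, $p$-periodic, Lipschitz and not identically zero.

**Counting.** Write $N=\theta q^\ell$ with $1/q<\theta\le1$, and pad all expansions to length $\ell$. Fix $(a,b)$ of type $\mathfrak C_j$, and suppose that $n=(\ell-|a|-|b|)/p$ is an integer. The words $ayb$ form a proportion $q^{-|a|-|b|}\mathbb P(R_n)$ of all words of length $\ell$. Among them, $y$ has law $\mathbb P_n$ and $\log m=pn\log q+O(1)$.

To impose $m<N$, prescribe also $y_1,\dots,y_i$ for a fixed $i$. The rest of $y$ then has law $\mathbb P_{n-T_i}$, and the fixed prefix changes $X^n$ by $o_P(1)$. So the limit of $X^n$ is still $B$. The prefix decides whether $m<N$, unless $\theta$ lies in its interval, which has length at most $q^{-i}$.

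Sum over the prefixes and let $i\to\infty$. For bounded continuous $F$ we obtain, uniformly in $\theta$,
$$q^{-\ell}\sum_{m=ayb<N}F\Bigl(\frac{L_{\mathfrak C_j^*}(X^n)}{\sqrt{p\log q}}\Bigr)=\frac{q^{-|b|}\,|I_a\cap[0,\theta)|}{\mathbb E\tau_1}\,\mathbb EF(Z_j)+o(1).\tag{13}$$
The left side is $O(q^{-|a|-|b|})$, which is summable over $(a,b)$. So we may argue for each pair separately and sum by dominated convergence.

**(a)** By (R1), $\Delta(n)=o(n)$ for each $\phi_{a,b}$. Proposition 7 gives $\log|x(m)|=\lambda(\mathfrak C_j)n+o_P(n)$ along all $n$. In particular $x(m)\ne0$ with probability tending to one. Together with (13) for $F=1$, this proves (a).

**(b), (c)** Each of the countably many sets $|a|+|b|+pE_{\phi_{a,b}}$ has density zero. Choose a set $E$ of density zero that contains all but finitely many elements of each of them. Then $\mathcal E=\{N:\lceil\log_qN\rceil\in E\}$ has logarithmic density zero. Proposition 7 and (13) give (b), and Lemma 8 gives (c).

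**(d)** Fix $(a,b)$ and put $\phi=\phi_{a,b}$. Since $\Gamma'$ has finite index, some power $z^{pt}$ with $t\ge1$ is a concatenation of words of $\mathcal K$. Since $E_\phi$ has upper Banach density zero, there is $i_0$ such that every $n$ has $n+it\notin E_\phi$ for some $0\le i\le i_0$.

Under $\mathbb P_{n+it}$, the word $y$ begins with $z^{pti}$ with probability bounded below. On this event the remainder has law $\mathbb P_n$.

The non-negative rows $uA_a$ and $uA_aA_z^{pti}$ have the same support. Deleting $z^{pti}$ therefore changes the value of $x$ by a factor bounded above and below. It changes $X^n$ by $o_P(1)$. So the estimates of Proposition 7 and Lemma 8 at time $n+it$ imply the same estimates at time $n$, with no term $\Delta(n)$. No exceptional set is needed. ∎

## 9. Complements

**When the limit is Gaussian.** *The variable $Z=L_{\mathfrak C}(B)$ is Gaussian, possibly degenerate, if and only if all $B_\kappa$ occurring in $\mathfrak C$ coincide.*

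Sufficiency is clear. Conversely, let $\sigma^2$ be the largest variance of these $B_\kappa(1)$. Then $Z$ is a supremum of centred Gaussian variables of variance at most $\sigma^2$. The Gaussian Poincaré inequality gives $\operatorname{Var}Z\le\sigma^2$, with equality only if $Z$ is an affine functional of $B$.

If $Z$ is Gaussian, comparing tails in $Z\ge B_\kappa(1)$ forces equality. Each $Z-B_\kappa(1)$ is then Gaussian and non-negative, hence constant. So the $B_\kappa$ coincide.

**Algebraicity is needed.** Let $q=2$, let $A_1$ be the rotation by $\pi\vartheta$, let $A_0=\operatorname{diag}(1,0)$, and let $u=v^{\mathsf T}=(1,0)$. Then $x(m)=\prod\cos(k\pi\vartheta)$, where $k$ runs over the lengths of the maximal runs of ones in $m$.

For a Baire-generic irrational $\vartheta$ we have $\sum_k2^{-k}\log|\cos(k\pi\vartheta)|=-\infty$. For each $k$, almost all $m$ have asymptotically $2^{-k-2}\log_2m$ runs of length $k$. So $x$ never vanishes, yet $\log|x(m)|/\log m\to-\infty$ on a set of density one.

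**The exceptional set.** *One can take $\mathcal E=\emptyset$ in Theorem 1(b) for every $x$ if and only if every non-degenerate algebraic recurrence satisfies*
$$\log|u(n)|=n\log\varrho+o(\sqrt n).\tag{14}$$

If (14) holds, then $\Delta(n)=o(\sqrt n)$ in Proposition 7, and no exceptions arise.

Conversely, let $x(m)=u(\ell)$, where $\ell$ is the number of digits of $m$. This sequence is $q$-regular. By (R1) and (R2), all $\lambda_j$ equal $\log_q\varrho$ and all $Z_j$ vanish. A fixed positive proportion of the $m<q^\ell$ have exactly $\ell$ digits, so (b) along $N=q^\ell$ gives (14).
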